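\documentclass{amsart}
\usepackage{amssymb,mathtools,fullpage,hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{conj}[equation]{Conjecture}
\theoremstyle{definition}
\newtheorem{ex}[equation]{Example}
\theoremstyle{remark}
\newtheorem{setup}[equation]{Setup}

\newcommand{\rank}{\operatorname{rank}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Kos}{\operatorname{Kos}}
\newcommand{\Db}{\operatorname{D}^{\mathrm{b}}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\ce}{\coloneqq}

\title[Exponential bounds for matrix factorizations and sheaf cohomology]{Exponential bounds for graded matrix factorizations and sheaf cohomology in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

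\begin{document}

\begin{abstract}
Brown and Walker showed that the graded Buchweitz-Greuel-Schreyer Conjecture would give a lower bound of order $2^{n/2}$ for the total rank of the Beilinson spectral sequence of any nonzero complex on a smooth non-Fano hypersurface in $\PP^n$. We prove exponential lower bounds for both problems, unconditionally, in every positive characteristic. The base is smaller than the conjectured $\sqrt{2}$, but it depends only on the characteristic, and not on the degree of the hypersurface.
\end{abstract}

\maketitle

\section{Introduction}

Let $k$ be an algebraically closed field and $f \in S \ce k[x_0, \dots, x_n]$ a nonzero form of degree $d \ge 2$. A \emph{graded matrix factorization} $F$ of $f$ consists of finitely generated graded free $S$-modules $F^0$, $F^1$ and degree $0$ maps $s^0 \colon F^0 \to F^1$, $s^1 \colon F^1(-d) \to F^0$ whose composite in either order is multiplication by $f$. We put $\rank(F) \ce \rank(F^0) + \rank(F^1)$, and we call $F$ \emph{trivial} if it is isomorphic to a sum of twists of the factorizations $1 \cdot f$ and $f \cdot 1$. The conjecture of Buchweitz-Greuel-Schreyer \cite[Conjecture A]{BGS} has the following weak graded form, studied by Brown-Walker in \cite{BW}.

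\begin{conj}
\label{conj:BGS}
If $V(f) \subseteq \PP^n_k$ is smooth, then $\rank(F) \ge 2^{\lfloor n/2 \rfloor + 1}$ for every nontrivial graded matrix factorization $F$ of $f$.
\end{conj}

Write $i \colon X = V(f) \hookrightarrow \PP^n_k$ for the inclusion. To an object $\cC \in \Db(X)$, Brown-Walker attach the number
$$
\rho(\cC) \ce \sum_{r = 0}^n \sum_{j \in \Z} \dim_k \mathbf{R}^j\Gamma\left(\PP^n_k, i_*(\cC) \otimes \Omega^r_{\PP^n_k}(r)\right),
$$
which is the total rank of the first page of the Beilinson spectral sequence of $i_*(\cC)$.

\begin{conj}[\cite{BW} Conjecture 1.3]
\label{conj:BW}
If $X$ is smooth and irreducible and $d \ge n+1$, then $\rho(\cC) \ge 2^{\lfloor n/2 \rfloor + 1}$ for every nonzero $\cC \in \Db(X)$.
\end{conj}

The main theorem of \cite{BW} says that Conjecture~\ref{conj:BGS} implies Conjecture~\ref{conj:BW}, and conversely when $d = n+1$. Both conjectures predict growth like $\sqrt{2}^{\,n+1}$. We prove that, in positive characteristic, both quantities do grow exponentially. For a prime $p$, set
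$$
\gamma_p \ce \max \left\{ (q/\pi)^{1/(q-1)} : q = p, p^2, p^3, \dots \right\} > 1.
$$
For instance, $\gamma_2 = (8/\pi)^{1/7} > 1.14$, $\gamma_3 = (9/\pi)^{1/8} > 1.14$, and $\gamma_5 = (5/\pi)^{1/4} > 1.12$.

\begin{thm}
\label{introthm}
Assume $k$ has characteristic $p > 0$.
\begin{enumerate}
\item Let $c$ be the height of the ideal $(f, \partial f/\partial x_0, \dots, \partial f/\partial x_n)$. Every nontrivial graded matrix factorization $F$ of $f$ satisfies $\rank(F) \ge \gamma_p^{\,c}$. In particular, $\rank(F) \ge \gamma_p^{\,n+1}$ if $X$ is smooth.
\item If $X$ is smooth and irreducible and $d \ge n+1$, then $\rho(\cC) \ge \gamma_p^{\,n+1}$ for every nonzero $\cC \in \Db(X)$.
\end{enumerate}
\end{thm}

It is essential for (2) that the base in (1) does not depend on $d$, because there the degree grows with the dimension. Theorem~\ref{precise} gives a finer bound, which reaches the conjectured one for a class of factorizations in characteristic $2$ (Example~\ref{ex:two}). We do not, however, prove either conjecture in full: the base $\gamma_p$ is less than $\sqrt{2}$ and tends to $1$ as $p \to \infty$, and we obtain nothing in characteristic $0$ or for ungraded factorizations.

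Earlier exponential bounds concern special classes of factorizations. Quadrics are covered by Kn\"orrer periodicity \cite{knorrer}, and Erman \cite{erman} treats generic polynomials of given strength. For Ulrich bundles in characteristic $0$, Lopez-Raychaudhury-Takahashi \cite{LRT} give a bound that is linear in $n$, and Dhillon-Ramanathan-Visscher \cite{DRV} prove a divisibility theorem that yields an exponential bound in each fixed degree, and the conjectured bound in even degree.

The work closest to ours in method is VandeBogert's proof of the generalized total rank conjecture over regular rings of characteristic $2$ \cite{V}, which, like Walker's proof of the total rank conjecture \cite{walker}, estimates the homology of a tensor square from both sides. Writing $h$ for the length of homology and $N$ for the dimension of the ring, VandeBogert shows that
\begin{equation}
\label{eqn:V}
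2^N h(Y) \le h(Y \otimes Y) \le \rank(Y) \, h(Y)
\end{equation}
for a differential module $Y$ with finite length homology and a finite free flag, i.e.\ a basis in which the differential is strictly triangular. The first inequality comes from Tate cohomology, and Proposition~\ref{smith} adapts his idea to periodic complexes and to all primes; a topological analogue for odd primes, joint with Walker, is announced in \cite{V}. The second inequality is the obstacle. Periodic complexes need not have flags, and for them it can fail by an exponential factor (Example~\ref{ex:fail}). Our main point, Proposition~\ref{tensor}, is that for the complexes arising from smooth hypersurfaces it fails by a factor of at most $\pi^N$, regardless of the degree and of the number of tensor factors. To see this, we tensor with a very large Koszul complex, over which a flag appears, and we use a Hopf algebra to control how much homology this destroys.

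\subsection*{Conventions} Complexes carry a cohomological and an internal degree, and bidegrees are listed in that order. A \emph{shift} may change either degree. For a Koszul complex $K$, we write $K_i$ and $H_i(K)$ for its term and its homology in cohomological degree $-i$. Tensor products and their symmetries follow the Koszul sign rule.

\begin{setup}
From now on, $k$ is algebraically closed of characteristic $p > 0$, and $S$ is a standard graded polynomial ring over $k$ in $N \ge 1$ variables. In the notation above, $N = n+1$.
\end{setup}

\section{Background}

\subsection{Matrix factorizations and periodic complexes}
Fix $d \ge 1$, and let $\Gamma \ce k[u^{\pm 1}]$, where $u$ has bidegree $(2, -d)$. A graded matrix factorization of $f \in S_d$ is the same as a finitely generated bigraded free $S[u^{\pm 1}]$-module with an endomorphism $D$ of bidegree $(1,0)$ such that $D^2 = uf$. Its rank is the rank of this free module. It is \emph{reduced} if $D \otimes_S k = 0$. When $f \ne 0$, every factorization is the sum of a reduced one and a trivial one. The tensor product over $S[u^{\pm 1}]$, written $\otimes$, of factorizations of $f$ and $f'$ is a factorization of $f + f'$.

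A \emph{periodic complex of period $d$} is a factorization of $0 \in S_d$. For any differential bigraded $\Gamma$-module $M$, we set
$$
h(M) \ce \rank_\Gamma H(M) = \dim_k H^0(M) + \dim_k H^1(M) = \sum_{j = 0}^{d-1} \dim_k H(M)_j.
$$
This number is invariant under shifts and subadditive on short exact sequences. We say that a form $y$ \emph{annihilates} a factorization $F$ if multiplication by $y$ on $F$ is null-homotopic. Such forms are the homogeneous elements of an ideal, and they annihilate all summands of $F$ and all products $F \otimes F'$. If a system of parameters annihilates a periodic complex $Y$, then $h(Y) < \infty$.

\begin{lem}
\label{basic}
Let $Y$ be a periodic complex.
\begin{enumerate}
\item On bounded complexes of graded $S$-modules, the functor $Y \otimes_S -$ preserves short exact sequences and quasi-isomorphisms.
\item For forms $g_1, \dots, g_\mu$, we have $h(Y \otimes_S \Kos(g_1, \dots, g_\mu)) \le 2^\mu h(Y)$, with equality if every $g_i$ annihilates $Y$.
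\item If $Y$ is reduced and nonzero, then $h(Y) > 0$.
\end{enumerate}
\end{lem}

\begin{proof}
The terms of $Y$ are flat, and a bounded exact complex breaks into finitely many short exact sequences; this gives (1). For (2), note that $Y \otimes_S \Kos(g)$ is the cone of multiplication by $g$, and induct on $\mu$. Applying (1) and (2) to the Koszul complex on the variables, we get $\rank(Y) = h(Y \otimes_S k) \le 2^N h(Y)$ when $Y$ is reduced, which proves (3).
\end{proof}

Let $Q$ be a power of $p$. The \emph{$Q$-th Frobenius pullback} of a factorization is its base change along the $k$-algebra map $S \to S$ that raises each variable to the $Q$-th power. It preserves ranks and tensor products and multiplies internal degrees, including the period, by $Q$. The map is free of rank $Q^N$, so the pullback multiplies $h$ by $Q^N$. Since $k$ is perfect, the image of any form is the $Q$-th power of a form of the same degree as the original.

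\subsection{The Brown-Walker formula}
The passage from factorizations to sheaves rests on the following result.

\begin{thm}[\cite{orlov} Theorem 2.5, \cite{BW} Theorem 3.3(2)]
\label{BWformula}
Let $X = V(f) \subseteq \PP^n_k$ be smooth and irreducible of degree $d \ge n+1$. There is a fully faithful functor $\Psi$ from $\Db(X)$ to the homotopy category of graded matrix factorizations of $f$ such that $\rank(F) = \rho(\cC)$ whenever $F$ is reduced and isomorphic to $\Psi(\cC)$.
\end{thm}

\subsection{Koszul homology of powers of the maximal ideal}
We need a vanishing theorem of Bruns-Conca-R\"omer, which holds in every characteristic.

\begin{thm}[\cite{BCR} Corollary 3.7]
\label{BCRthm}
Let $P$ be a standard graded polynomial ring over a field, and let $K$ be the Koszul complex over $P$ on all monomials of degree $s \ge 1$. Then $H_i(K)_j = 0$ for $j \ge (i+1)s + i$.
\end{thm}

\subsection{Tate cohomology}
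Let $C$ be the cyclic group of order $p$, and choose $0 \ne v \in H^2(C, k)$. For a complex $M$ of $kC$-modules, let $T^*(M) \ce H^*(C, M)[v^{-1}]$. The functor $T^*$ inverts quasi-isomorphisms and takes short exact sequences to long exact sequences, and $\dim_k T^i(k) = 1$ for all $i$. By Shapiro's Lemma, $T^*$ vanishes on \emph{induced} complexes, i.e.\ those isomorphic to $kC \otimes_k M'$ for a complex $M'$ of vector spaces. If $V$ is a free $kC$-module, then $M \otimes_k V$, with the diagonal action, is induced.

For a differential bigraded $\Gamma$-module $M$ with an action of $C$, put $\tau(M) \ce \sum_{j=0}^{d-1} \dim_k T^0(M_j)$. The $j$-th summand depends only on $j$ modulo $d$, so $\tau$ is unchanged by internal shifts. The only simple $kC$-module is $k$, so a complex with finite-dimensional cohomology is an iterated extension of shifts of $k$ in the derived category. Therefore
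\begin{equation}
\label{eqn:tau}
\tau(M) \le h(M).
\end{equation}

\section{Proof of Theorem~\ref{introthm}}

We begin with the counterpart of the first inequality in \eqref{eqn:V}.

\begin{prop}
\label{smith}
If $Y$ is a periodic complex with $h(Y) < \infty$, then $h(Y^{\otimes p}) \ge p^N h(Y)$.
\end{prop}

\begin{proof}
Let $B$ be the $p$-th tensor power of $S$ over $k$, and let $L$ be the $p$-th tensor power of $Y$ over $\Gamma$. The group $C$ acts on both by cyclic permutations, the terms of $L$ are free over $B$, and $L \otimes_B S = Y^{\otimes p}$, where $B \to S$ is multiplication. By \eqref{eqn:tau}, it suffices to show that $\tau(L \otimes_B S) = p^N h(Y)$.

Every bigraded $\Gamma$-module is free, so there is a $\Gamma$-linear homotopy equivalence $H(Y) \to Y$. Its $p$-th tensor power is an equivariant quasi-isomorphism from the $p$-th tensor power of $H(Y)$ over $\Gamma$ to $L$. Choose a homogeneous basis of $H(Y)$. Each of the $h(Y)$ tensors $b \otimes \cdots \otimes b$ spans a shift of $\Gamma$ with trivial action, and the remaining basis tensors span an induced module. Hence $\tau(L) = h(Y)$.

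Write $B = B' \oplus B''$, where $B'$ is spanned by the $C$-invariant monomials and $B''$ by the others. Then $B'$ is the polynomial ring on the elements $x \otimes \cdots \otimes x$, for $x$ a variable of $S$, and $B''$ is a $B'$-submodule that is free over $kC$. As $x \otimes \cdots \otimes x$ maps to $x^p$, the ring $S$ is free of rank $p^N$ over $B'$. Multiplication gives an exact sequence of equivariant graded $B$-modules
$$
0 \to M \to B \otimes_{B'} S \to S \to 0.
$$
The summand $B' \otimes_{B'} S$ maps isomorphically onto $S$. Thus $M \cong B'' \otimes_{B'} S$ as a $kC$-module, and so $M$ is free over $kC$.

The Koszul resolution of $B$ over $B \otimes_k B$ is equivariant. Tensoring it with $M$ gives a finite equivariant resolution of $M$ by the $B$-modules $B \otimes_k \bigwedge^i B_1 \otimes_k M$, where $B_1$ is the space of linear forms. Consequently, $L \otimes_B M$ has a finite resolution by the complexes $L \otimes_k \bigwedge^i B_1 \otimes_k M$. These are induced, so $T^*$ vanishes on $L \otimes_B M$ in each internal degree. We conclude that
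$$
\tau(L \otimes_B S) = \tau(L \otimes_{B'} S) = p^N \tau(L) = p^N h(Y). \qedhere
$$
\end{proof}

Next, we show that a periodic complex acquires a flag over any Koszul complex whose homology lies in low enough degrees. The proof uses the standard device of modifying a Maurer-Cartan element by successive gauge transformations.

\begin{lem}
\label{flag}
Let $K$ be the Koszul complex on a finite list of forms in $S$, and assume $H_i(K)_j = 0$ whenever $j \ge (i+1)d/2$. For any periodic complexes $Y$ and $Y'$ of period $d$, we have
$$
h(Y \otimes Y' \otimes_S K) \le \rank(Y') \, h(Y \otimes_S K).
$$
\end{lem}

\begin{proof}
Write $Y' = S \otimes_k V$ as a bigraded module, where $V$ is a free $\Gamma$-module. Define the \emph{weight} of an element of bidegree $(a, j)$ to be $j + ad/2$. Since $u$ has weight $0$, the weight gives a grading of $V$ and of $\End_\Gamma(V)$ by $\Gamma$-submodules. Consider the dg algebra $E \ce K \otimes_k \End_\Gamma(V)$, with differential $\partial$ induced by that of $K$. We have $E = E^+ \oplus E^-$, where $E^+$ involves the endomorphisms of $V$ of positive weight and $E^-$ those of nonpositive weight. Both summands are stable under $\partial$, and $E^+$ is closed under multiplication.

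The differential on $K \otimes_S Y' = K \otimes_k V$ has the form $\partial + D$, where $D \in E$ has bidegree $(1, 0)$ and
\begin{equation}
\label{eqn:MC}
\partial(D) + D^2 = 0.
\end{equation}
We claim that, after conjugating by an automorphism of $K \otimes_k V$, we may take $D \in E^+$. Write $D = \sum_i D_i$ with $D_i \in K_i \otimes_k \End_\Gamma(V)$, and suppose that $D_0, \dots, D_{i-1} \in E^+$ for some $i \ge 0$. By \eqref{eqn:MC},
$$
\partial(D_i) = - \sum_{a + b = i-1} D_a D_b \in E^+,
$$
so the component $D_i^-$ of $D_i$ in $E^-$ is a cycle. If $\alpha \otimes \varphi$ is a term of $D_i$ with $\alpha \in (K_i)_j$, then $\varphi$ has bidegree $(i+1, -j)$ and hence weight $(i+1)d/2 - j$. The coefficients of $D_i^-$ therefore have internal degree at least $(i+1)d/2$. By hypothesis, $D_i^- = \partial(g)$ for some $g \in K_{i+1} \otimes_k \End_\Gamma(V)$ of bidegree $(0,0)$. The element $g$ is nilpotent, and
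$$
(1+g)(\partial + D)(1+g)^{-1} = \partial + D', \quad \text{where} \quad D' \ce \big((1+g)D - \partial(g)\big)(1+g)^{-1}.
$$
We have $D'_a = D_a$ for $a < i$, and $D'_i = D_i - \partial(g) \in E^+$. Since $K$ is bounded, finitely many such steps prove the claim.

Now list a homogeneous basis $v_1, \dots, v_r$ of $V$ in order of nonincreasing weight. As $D \in E^+$, the submodules $K \otimes_k (\Gamma v_1 + \dots + \Gamma v_a)$ are subcomplexes, and their $r = \rank(Y')$ successive quotients are shifts of $K \otimes_k \Gamma$. Tensor this filtration with $Y$, and use the subadditivity of $h$.
\end{proof}

The next lemma recovers the homology of a complex from its tensor product with an auxiliary one. It rests on the familiar fact that, over a finite-dimensional Hopf algebra, the tensor product of any module with the regular module is naturally free.

\begin{lem}
\label{hopf}
Let $z_1, \dots, z_N$ be a homogeneous system of parameters of $S$, and let $Q$ be a power of $p$. Set $P \ce k[z_1, \dots, z_N]$ and $A \ce P/(z_1^Q, \dots, z_N^Q)$. If $W$ is a periodic complex annihilated by $z_1^Q, \dots, z_N^Q$, and $U$ is a bounded complex of finitely generated graded $A$-modules, then
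$$
2^N \, h(W) \, \dim_k H(U) \le Q^N \, h(W \otimes_P U).
$$
\end{lem}

\begin{proof}
Since $S$ is free over $P$, Lemma~\ref{basic}(1) applies also to $W \otimes_P -$. Let $U'$ be the complex $U \otimes_k A$, with $z_i$ acting as $z_i \otimes 1 + 1 \otimes z_i$. It is a complex of $A$-modules, because $Q$ is a power of $p$. A graded composition series of the second factor filters $U'$ by $Q^N$ shifts of $U$, so
$$
h(W \otimes_P U') \le Q^N h(W \otimes_P U).
$$

Let $U''$ be the same complex of vector spaces, with $A$ acting on the second factor alone. The map $U'' \to U'$ given by $w \otimes a \mapsto a \cdot (w \otimes 1)$ is an $A$-linear chain map. It is bijective, since the monomials in the elements $z_i \otimes 1 + 1 \otimes z_i$ with all exponents less than $Q$ form a basis of $A \otimes_k A$ over $A \otimes 1$. As a complex of graded vector spaces, $U$ is homotopy equivalent to $H(U)$. Therefore $U'$ is homotopy equivalent to a sum of $\dim_k H(U)$ shifts of $A$, and
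$$
h(W \otimes_P U') = h(W \otimes_P A) \, \dim_k H(U).
$$
Finally, $A$ is resolved by the Koszul complex on $z_1^Q, \dots, z_N^Q$, so $h(W \otimes_P A) = 2^N h(W)$ by Lemma~\ref{basic}.
\end{proof}

We can now replace the second inequality in \eqref{eqn:V}. Define a continuous increasing function by
$$
\lambda(\theta) \ce
\begin{cases}
\theta / \sin\theta, & 0 < \theta \le \pi/2; \\
\theta, & \theta \ge \pi/2.
\end{cases}
$$

\begin{prop}
\label{tensor}
Let $Y$ and $Y'$ be periodic complexes of period $d$. If $Y$ is annihilated by a system of parameters consisting of forms of degree $m$, then
$$
h(Y \otimes Y') \le \lambda(\pi m/d)^N \, \rank(Y') \, h(Y).
$$
\end{prop}

\begin{proof}
Let $Q$ be a power of $p$ large enough that $s \ce \lfloor Qd/(2m) \rfloor - N$ is positive, and put $\theta_Q \ce \pi Q/(2s)$. Since $\theta_Q \to \pi m/d$ as $Q \to \infty$, it suffices to prove the inequality with $\lambda(\theta_Q)$ in place of $\lambda(\pi m/d)$. Replace $Y$ and $Y'$ by their $Q$-th Frobenius pullbacks; this multiplies both sides by $Q^N$. The period is now $Qd$, and $Y$ is annihilated by $z_1^Q, \dots, z_N^Q$, where $z_1, \dots, z_N$ is a system of parameters of degree $m$. So is $W \ce Y \otimes Y'$.

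Let $P \ce k[z_1, \dots, z_N]$, let $K$ be the Koszul complex over $P$ on all monomials of degree $s$ in the $z_i$, and let $\mu$ be the number of these monomials. The ring $S$ has a homogeneous $P$-basis in degrees at most $N(m-1)$, and $H_i(S \otimes_P K) = S \otimes_P H_i(K)$. By Theorem~\ref{BCRthm}, $H_i(S \otimes_P K)_j \ne 0$ therefore forces
$$
j < m\big((i+1)s + i + N\big) \le m(i+1)(s + N) \le (i+1)Qd/2.
$$
Hence Lemmas~\ref{flag} and~\ref{basic}(2) give
\begin{equation}
\label{eqn:upper}
h(W \otimes_P K) \le \rank(Y') \, h(Y \otimes_P K) \le 2^\mu \rank(Y') \, h(Y).
\end{equation}

Put $b \ce \min(s, Q)$ and $U \ce K \otimes_P P/(z_1^b, \dots, z_N^b)$. Grading $P$ so that each $z_i$ has degree $1$, we have an identity of polynomials
$$
\sum_{i, j} (-1)^i \dim_k H_i(U)_j \, t^j = (1 - t^s)^\mu \left( \frac{1 - t^b}{1 - t} \right)^N.
$$
Evaluate at $t = \exp(\pi\sqrt{-1}/s)$ and take absolute values. As $\pi b/(2s) = \min(\pi/2, \theta_Q)$, we get
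\begin{equation}
\label{eqn:lower}
\dim_k H(U) \ge 2^\mu \left( \frac{\sin(\pi b/(2s))}{\sin(\pi/(2s))} \right)^N \ge 2^\mu \left( \frac{2s}{\pi} \sin\frac{\pi b}{2s} \right)^N = 2^\mu \left( \frac{Q}{\lambda(\theta_Q)} \right)^N.
\end{equation}

Since $b \le Q$, Lemma~\ref{hopf} applies to $U$. Also, $U$ is quasi-isomorphic to the tensor product of $K$ with the Koszul complex on $z_1^b, \dots, z_N^b$, so $h(W \otimes_P U) \le 2^N h(W \otimes_P K)$ by Lemma~\ref{basic}. Thus
$$
h(W) \, \dim_k H(U) \le Q^N h(W \otimes_P K).
$$
Substituting \eqref{eqn:upper} and \eqref{eqn:lower} and cancelling $2^\mu Q^N$ yields $h(W) \le \lambda(\theta_Q)^N \rank(Y') \, h(Y)$.
\end{proof}

\begin{thm}
\label{precise}
Let $F$ be a nontrivial graded matrix factorization of a nonzero form $f \in S$ of degree $d$. If $F$ is annihilated by a system of parameters consisting of forms of degree $m$, then, for every power $q > 1$ of $p$,
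$$
\rank(F)^{q-1} \ge \left( \frac{q}{\lambda(\pi m/d)} \right)^N.
$$
\end{thm}

\begin{proof}
Discarding a trivial summand, we may assume that $F$ is reduced and nonzero. Fix $\ell \ge 1$, and form the tensor product of $\ell$ copies of $F$ in disjoint sets of variables. Its $p$-th Frobenius pullback is a reduced factorization of $g^p$, for some form $g$ of degree $d$ in $\ell N$ variables. Tensor it with the factorization $g \cdot (-g^{p-1})$ of $-g^p$. The result is a reduced periodic complex $Y$ of period $pd$ and rank $2\rank(F)^\ell$, which is annihilated by a system of parameters of degree $pm$. In particular, $0 < h(Y) < \infty$ by Lemma~\ref{basic}(3), and all tensor powers of $Y$ have finite $h$.

Apply Proposition~\ref{smith} repeatedly, and then apply Proposition~\ref{tensor} once, with $Y' = Y^{\otimes (q-1)}$:
$$
q^{\ell N} h(Y) \le h(Y^{\otimes q}) \le \lambda(\pi m/d)^{\ell N} \left( 2\rank(F)^\ell \right)^{q-1} h(Y).
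$$
Cancel $h(Y)$, take $\ell$-th roots, and let $\ell \to \infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{introthm}]
For (1), we may again assume that $F$ is reduced and nonzero. The map $s^1$, extended by zero on $F^0$, is a null-homotopy for $f$. Differentiating the matrix identity $D^2 = uf$ shows that $u^{-1} \partial D/\partial x_i$ is a null-homotopy for $\partial f/\partial x_i$. Hence every form in $J \ce (f, \partial f/\partial x_0, \dots, \partial f/\partial x_n)$ annihilates $F$.

Restrict $F$ to a general $c$-dimensional linear subspace of $\mathbb{A}^{n+1}_k$. The restriction is a reduced factorization, of the same rank, of a nonzero form of degree $d$. The image of $J$ is primary to the homogeneous maximal ideal and is generated in degrees at most $d$. As $k$ is infinite, it contains a system of parameters of degree $d$, and these forms annihilate the restriction. Theorem~\ref{precise}, with $N = c$ and $m = d$, gives $\rank(F)^{q-1} \ge (q/\pi)^c$ for every power $q > 1$ of $p$. If $X$ is smooth, then $c = n+1$ by the Jacobian criterion. This proves (1).

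For (2), let $F$ be a reduced factorization isomorphic to $\Psi(\cC)$, with $\Psi$ as in Theorem~\ref{BWformula}. Since $\Psi$ is faithful and $\cC \ne 0$, the factorization $F$ is nontrivial. Therefore $\rho(\cC) = \rank(F) \ge \gamma_p^{\,n+1}$.
\end{proof}

\section{Examples}

Our first example shows that an exponential factor in Proposition~\ref{tensor} cannot be avoided.

\begin{ex}
\label{ex:fail}
Let $p = 2$, and consider the square-zero matrix
$$
\Delta = \begin{pmatrix} xy & x^2 \\ y^2 & xy \end{pmatrix} = \begin{pmatrix} x \\ y \end{pmatrix} \begin{pmatrix} y & x \end{pmatrix}
$$
over $k[x,y]$, a known example of a differential module without a flag (see \cite{BE}). Its kernel is generated by the column $(x, y)^{\mathrm{T}}$, and its image is the maximal ideal times its kernel, so its homology is $k$. The two off-diagonal matrix units are null-homotopies for $x^2$ and $y^2$. Take the tensor product over $k$ of $\ell$ copies of this differential module, and use the resulting matrix for both maps of a periodic complex $Y$ in $N = 2\ell$ variables. We have $d = 4$, $m = 2$, $\rank(Y) = 2^{\ell+1}$, and $h(Y) = 2$. Propositions~\ref{smith} and~\ref{tensor} give
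$$
\tfrac{1}{2}\sqrt{2}^{\,N} \le \frac{h(Y \otimes Y)}{\rank(Y) \, h(Y)} \le (\pi/2)^N.
$$
Thus the constant $\lambda(\pi/2) = 1.57\ldots$ cannot be lowered below $\sqrt{2} = 1.41\ldots$.
\end{ex}

When the annihilating forms have small degree, Theorem~\ref{precise} gives the full conjectured bound in characteristic~$2$.

\begin{ex}
\label{ex:two}
Let $p = 2$ and $n \ge 1$, and let $F$ be a nontrivial factorization of $f$ that is annihilated by a system of parameters of degree $m \le d/3$. Taking $q = 2$ in Theorem~\ref{precise}, we obtain
$$
\rank(F) \ge \left( 3\sqrt{3}/\pi \right)^{n+1} > 1.65^{\,n+1} > 2^{\lfloor n/2 \rfloor + 1},
$$
where the last step uses $1.65^2 > 2$ and $1.65^3 > 4$. So $F$ satisfies the inequality in Conjecture~\ref{conj:BGS}.
\end{ex}

We close with a splitting criterion in the direction of \cite[Conjecture B]{BGS}.

\begin{ex}
Let $X = V(f) \subseteq \PP^n_k$ be smooth, with $n \ge 2$. Let $\cE$ be a vector bundle on $X$ with $H^i(X, \cE(j)) = 0$ for $0 < i < n-1$ and all $j$, and suppose $\cE$ is not a sum of twists of $\mathcal{O}_X$. The module $\bigoplus_j H^0(X, \cE(j))$ is maximal Cohen-Macaulay and not free over $S/(f)$. Up to a free summand, it is therefore the cokernel of $s^0$ for a nonzero reduced factorization $F$ \cite[Section 6]{eisenbud}. If this cokernel has rank $b$, then $\det(s^0)$ is a nonzero scalar multiple of $f^b$. The entries of $s^0$ have positive degree, so $bd \ge \rank(F^0) = \rank(F)/2$. By Theorem~\ref{introthm},
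$$
\rank(\cE) \ge \frac{\gamma_p^{\,n+1}}{2d}.
$$
This is exponential in $n$ as long as $d$ grows subexponentially, for instance for Calabi-Yau hypersurfaces.
\end{ex}

\end{document}
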